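\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\vir}{{\rm virt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
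\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}

\begin{document}

\title[Gromov-Witten classes of hypersurfaces in all genera]{Absolute and relative Gromov-Witten classes of smooth hypersurfaces in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth hypersurface in a smooth complex projective variety $X$, with no positivity assumption. We extend Gathmann's equation for raising an order of contact with $Y$ from genus zero to every genus. The correction terms are again combs with one component in $Y$, now weighted by a Brill-Noether class. We then solve the recursion: the relative virtual classes are given by a closed formula involving only the absolute virtual classes of $X$ and $Y$, gluing maps, and Chern classes. Both results are equalities in Chow groups.
\end{abstract}

\maketitle

In genus zero, the Gromov-Witten theories of a variety $X$, of a very ample hypersurface $Y$, and of the pair $(X,Y)$ are tied together by one equation of cycles. It is the main theorem of Gathmann's paper \cite[theorem 2.6]{G1}:
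\begin{equation}\label{gathmann}
(\alpha_k\psi_k+ev_k^*Y)\cdot[\bar M_\alpha(X,\beta)]^\vir=[\bar M_{\alpha+e_k}(X,\beta)]^\vir+[D_{\alpha,k}(X,\beta)]^\vir .
\end{equation}
Here $\bar M_\alpha(X,\beta)$ compactifies the space of rational curves having contact of order at least $\alpha_i$ with $Y$ at the marked point $x_i$. In this paper we prove such an equation for every genus and every smooth hypersurface, and we solve it in closed form.

Here are the results in informal terms. The last term of (\ref{gathmann}) consists of combs. A comb has a curve $C^{(0)}$ in $Y$ that carries $x_k$, and teeth attached at points $q_e$ where they have contact $m_e$ with $Y$. It occurs when the line bundle
\[ M=f^*\OO(Y)\Big(\sum m_eq_e-\sum\alpha_ix_i\Big) \]
on $C^{(0)}$ has degree zero. If $C^{(0)}$ has genus $g_0$, the right condition is that $M$ has degree between $0$ and $g_0$ and is a limit of effective line bundles on smooth curves. So the comb must be weighted by the class $W$ of the closure of the Brill-Noether locus. With this change (\ref{gathmann}) holds in general (theorem \ref{main-thm}).

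To use the recursion one needs to know $W$. One also needs a starting point, because the class for $\alpha=0$ is in general not the absolute virtual class. Both come from the same piece of algebra. Gluing defines an associative product $\star$ of classes on the stack of curves with a line bundle $L$. It is graded by the weight, which is the codimension plus $\chi(L)$. The total Chern class $c(-R\pi_*L)$ factors uniquely as $V\star S$, with $V$ in weights $\le0$ and $S-1$ in weights $>0$. We show that $W$ is the weight one part of $S$, and that the weight zero part of $V$ turns relative classes into absolute ones. Inverting this gives closed formulas for $W$ and for all relative classes (theorem \ref{closed-thm}). They involve no rubber spaces, no root stacks, and no constant terms of polynomials in a rooting parameter.

The paper is organized as follows. Section \ref{sec-moduli} defines the moduli spaces and compares them with the known ones. Section \ref{sec-incr} introduces the correction terms and the product, and states the two theorems. They are proved for the universal target $[\Aff^1/\Gm]$ in sections \ref{sec-rec} and \ref{sec-closed}, and pulled back to $X$ in section \ref{sec-general}. Section \ref{sec-enum} contains consequences and examples.

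We now describe the earlier work. Equation (\ref{gathmann}) builds on Vakil \cite{V}, and our proof of the recursion follows the plan of \cite{G1}: treat full contact first, forget points, then pull back. Replacing $\PP^N$ by the universal target is an idea of \cite{ACW} and \cite{AW}. When all intersection points with $Y$ are marked, the left side of (\ref{gathmann}) can be expressed in any genus by rubber classes on Li's spaces; see Katz \cite{K}, and \cite{G2} for Gathmann's own work in higher genus. That case of theorem \ref{main-thm} is therefore close to known results. Battistella, Nabijou and Ranganathan \cite{BNR} proved a version of the recursion for reduced invariants in genus one.

Maulik and Pandharipande \cite{MP} showed by an algorithm that the relative invariants are determined by those of $X$ and $Y$. Theorem \ref{closed-thm} is a closed formula for this, at the level of cycles. A comparison of absolute and relative classes with undetermined vertex terms follows from Li's degeneration formula \cite{Li}; see \cite{TZ} for examples, and \cite{Cr} for the components of the analogous universal spaces of twisted maps. In degree zero, $W$ is the double ramification cycle, for which Pixton's formula was proved in \cite{JPPZ} and \cite{BHPSS}. Our formula is of a different kind and covers all degrees. Abreu and Pagani \cite{AP} studied the wall-crossing of the Chern classes that form its leading term. Factorizations of Birkhoff type appear in Gromov-Witten theory in \cite{CG}, and the iteration that solves ours goes back to Atkinson \cite{At}. I have not found the product $\star$, or the resulting formulas, in the literature.

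\section{Moduli spaces of relative stable maps}\label{sec-moduli}

Throughout, $X$ is a smooth complex projective variety and $Y\subset X$ is any smooth hypersurface. For an $n$-tuple $\alpha$ of non-negative integers we use the notations $|\alpha|=n$, $\sum\alpha$, $\alpha\cup\alpha'$ and $\alpha+e_k$ of \cite{G1}.

\begin{convention}
Curves are proper and nodal. Unless stated otherwise they may be disconnected or empty. Chow groups have rational coefficients. The open substacks of finite type of our Artin stacks are quotient stacks, so they have Chow groups in the sense of \cite{EG}. We write $A(\cdot)$ for the limit, over these substacks, of the product of all their Chow groups. A class on a smooth stack acts on the Chow groups of any stack mapping to it.
\end{convention}

\begin{definition}
Let $\fP$ be the smooth stack of triples $(C,B,L)$, where $C$ is a curve, $B$ is an ample line bundle and $L$ is an arbitrary line bundle on $C$. Let $\fV\to\fP$ be the cone of sections $s\in H^0(C,L)$. We consider two classes in $A(\fV)$.
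\begin{enumerate}
\item $J$ is the virtual class given by the relative obstruction theory $R\pi_*L$, where $\pi$ is the universal curve.
\item $Z$ is the fundamental class of the closure $\fZ$ of the locus where $C$ is smooth and $s$ does not vanish identically on any component.
\end{enumerate}
\end{definition}

The polarization $B$ makes the universal curve projective and provides the quotient presentations. We usually omit it from the notation. Both $J$ and $Z$ have relative dimension $\chi(L)$ over $\fP$. For disconnected curves $\fZ$ is locally a product. It is empty if $L$ has negative degree on some connected component.

\begin{construction}\label{pullback}
Let $\fV(\alpha)$ be the stack of objects of $\fP$ with distinct smooth points $x_1,\dots,x_n$ and a section $s$ of $L(-\sum\alpha_ix_i)$. It is a closed substack of $\fV(0):=\fV(0,\dots,0)$. Sending an object to $(C,L(-\sum\alpha_ix_i),s)$ gives a smooth morphism $\tau:\fV(\alpha)\to\fV$.

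Fix an ample line bundle $H$ on $X$. A stable map $(C,x_1,\dots,x_n,f)$ has the polarization $\omega_C(\sum x_i)\otimes f^*H^3$ and the line bundle $f^*\OO(Y)$ with its canonical section. This defines
\[ \phi:\bar M_{g,n}(X,\beta)\to\fV(0). \]
The morphism $X\to\TT:=[\Aff^1/\Gm]\times B\Gm$ given by $Y$ and $H^3$ is smooth. Hence $\phi$ has the perfect obstruction theory $R\pi_*f^*T_{X/\TT}$, and a virtual pull-back $\phi^!$. Virtual pull-backs commute with proper push-forward and with Gysin maps, and they compose for compatible obstruction theories \cite{Ma}. For $G\in A(\fV)$ we put
\[ G_\alpha:=\phi^!\tau^*G, \]
a class on $\phi^{-1}\fV(\alpha)$. The same definition applies to the stack $\bar M^\bullet_n(X)$ of all $n$-pointed stable maps with possibly disconnected or empty domain.
\end{construction}

\begin{definition}
The space of relative stable maps is the closed substack $\bar M_{g,\alpha}(X,\beta):=\phi^{-1}\tau^{-1}\fZ$ of $\bar M_{g,n}(X,\beta)$. Its virtual class $[\bar M_{g,\alpha}(X,\beta)]^\vir$ is $Z_\alpha$.
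\end{definition}

This space has virtual codimension $\sum\alpha$, and it is empty if $\sum\alpha>Y\cdot\beta$. The choice of $H$ plays no role, since $\fZ$ is pulled back along the smooth morphism that forgets $B$.

\begin{lemma}\label{jets}
For $\alpha=(0,\dots,0)$ the class $J_\alpha$ is $[\bar M_{g,n}(X,\beta)]^\vir$. In general $J_\alpha$ is obtained from it by successive Gysin maps, and pushes forward to
\[ \prod_{i=1}^n\prod_{j=0}^{\alpha_i-1}(j\psi_i+ev_i^*Y)\cdot[\bar M_{g,n}(X,\beta)]^\vir . \]
\end{lemma}

\begin{proof}
The first claim is the composition rule for the smooth morphisms $X\to\TT\to B\Gm\times B\Gm\to pt$. For the second, $\fV(\alpha+e_k)$ is the zero locus in $\fV(\alpha)$ of the value of $s$ at $x_k$. This value lies in a line bundle whose first Chern class pulls back to $\alpha_k\psi_k+ev_k^*Y$. The obstruction theories of $\fV(\alpha)$ and $\fV(\alpha+e_k)$ differ by the same line bundle.
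\end{proof}

The following comparison explains our terminology. It is not used in the proofs of the main theorems.

\begin{proposition}\label{compare}
\begin{enumerate}
\item If $g=0$, $Y$ is very ample and $\sum\alpha\le Y\cdot\beta$, then $[\bar M_{0,\alpha}(X,\beta)]^\vir$ is the class defined in \cite{G1}.
\item If $\sum\alpha=Y\cdot\beta$, then $[\bar M_{g,\alpha}(X,\beta)]^\vir$ is the push-forward of the virtual class of the space of stable logarithmic maps with contact orders $\alpha$. By \cite{AMW} it is then also the push-forward of Li's relative class.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For a hyperplane in $\PP^N$ the bundle $T_{\PP^N/\TT}$ is an extension of $\OO(1)^N$ by $\OO$, so $\phi$ is smooth in genus zero. Hence $Z_\alpha$ is the class of the closure of the locus of irreducible curves that are not in the hyperplane and have the given contact. This is Gathmann's class by \cite[proposition 1.14]{G1}. For general $X$ he pulls it back along the map induced by $|Y|$. That pull-back composes with $\phi^!$ for $\PP^N$ to give $\phi^!$ for $X$.

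(2) By \cite{AW}, the logarithmic class is the virtual pull-back of the fundamental class of the stack of logarithmic maps to $[\Aff^1/\Gm]$, in which the maps with smooth domain and $s\ne0$ are dense. The forgetful map from this stack to $\fV(0)$ is finite. Indeed, finiteness is proved in \cite{Ch} for projective pairs. It carries over because $\fV(0)$ is covered smoothly by spaces of stable maps to $\PP(\OO(1,-1)\oplus\OO)$ over $\PP^a\times\PP^b$, relative to the zero section. So the fundamental class pushes forward to $\tau^*Z$, and we apply $\phi^!$.
\end{proof}

\section{Increasing the multiplicities}\label{sec-incr}

\begin{definition}
Over the connected curves in $\fP$, let $W$ be the push-forward to $\fP$ of the cycle $[\PP(\fZ)]$ of the projectivized cone. Over empty or disconnected curves put $W=0$. We write $\fW$ for the support of $W$.
\end{definition}

In genus $g$ and degree $d$, the Abel map is birational onto its image if $0\le d\le g$, and has positive-dimensional fibers if $d>g$. So for $0\le d\le g$ the cycle $W$ is the closure of the locus where $C$ is smooth and $H^0(C,L)\neq0$, and it has codimension $g-d$. For all other $d$ it is zero. For $d=0$ it is the universal double ramification cycle of \cite{BHPSS}.

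\begin{definition}\label{def-d}
Fix $g,\alpha,\beta$ and $1\le k\le n$. A comb type consists of an integer $r\ge0$ and the following data:
\begin{itemize}
\item a partition $(\alpha^{(0)},\dots,\alpha^{(r)})$ of $\alpha$ with $x_k$ in the part $\alpha^{(0)}$;
\item classes $\beta^{(0)}\in H_2(Y)$ and $\beta^{(1)},\dots,\beta^{(r)}\in H_2(X)$ adding up to $\beta$;
\item tuples $m^{(1)},\dots,m^{(r)}$ of positive integers, of lengths $\ell_i\ge1$;
\item genera $g_0,\dots,g_r$ with $g=g_0+\sum_{i>0}(g_i+\ell_i-1)$.
\end{itemize}
Writing $m^{(1)}\cup\dots\cup m^{(r)}=(m_1,\dots,m_\ell)$, we require
\begin{equation}\label{range}
0\le Y\cdot\beta^{(0)}+\sum_em_e-\sum\alpha^{(0)}\le g_0 .
\end{equation}
Denote the last $\ell$ marked points of $\bar M_{g_0,|\alpha^{(0)}|+\ell}(Y,\beta^{(0)})$ by $q_e$. The line bundle $M=f^*\OO(Y)(\sum m_eq_e-\sum\alpha_i^{(0)}x_i)$ maps this space to $\fP$. Let $\bar M^W$ be the preimage of $\fW$, equipped with the refined product of $W(M)$ and the virtual class. We put
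\[ D=\bar M^W\times_{Y^\ell}\prod_{i=1}^r\bar M_{g_i,\alpha^{(i)}\cup m^{(i)}}(X,\beta^{(i)}). \]
Its virtual class is $\frac{m_1\cdots m_\ell}{r!\,\ell_1!\cdots\ell_r!}$ times the Gysin pull-back of the product of the virtual classes along the diagonal of $Y^\ell$. Finally, $D_{g,\alpha,k}(X,\beta)$ is the disjoint union of the $D$ over all comb types.
\end{definition}

For $g=0$ we have $\ell_i=1$ and $W=1$, and (\ref{range}) is an equality. So this is the correction term of \cite{G1}.

\begin{theorem}\label{main-thm}
For every smooth hypersurface $Y\subset X$ and all $g,\alpha,\beta,k$, gluing maps $D_{g,\alpha,k}(X,\beta)$ into $\bar M_{g,\alpha}(X,\beta)$, and in the Chow group of the latter space
\[ (\alpha_k\psi_k+ev_k^*Y)\cdot[\bar M_{g,\alpha}(X,\beta)]^\vir=[\bar M_{g,\alpha+e_k}(X,\beta)]^\vir+[D_{g,\alpha,k}(X,\beta)]^\vir . \]
\end{theorem}

To solve this recursion we turn the formation of combs into a product.

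\begin{construction}\label{star}
Let $\fG$ be the stack of objects of $\fP$ together with a decomposition $C=C_1\cup C_2$ into two possibly empty subcurves without common component, and a positive integer $m_e$ for each node $q_e\in C_1\cap C_2$. In families, $C_1$ and $C_2$ are required to be flat over the base. The forgetful map $\gamma:\fG\to\fP$ is finite when the $m_e$ are bounded. There is a smooth morphism $\rho:\fG\to\fP\times\fP$ given by the \emph{left and right factors}
\[ \Big(C_1,\,L|_{C_1}\big(\textstyle\sum m_eq_e\big)\Big),\qquad\Big(C_2,\,L|_{C_2}\big(-\textstyle\sum m_eq_e\big)\Big). \]
For $F,G\in A(\fP)$ we put
\[ F\star G=\gamma_*\Big(\prod_em_e\cdot\rho^*(F\times G)\Big). \]
The same formula defines $F\star G\in A(\fV)$ for $G\in A(\fV)$: a section on the right factor is extended by zero over $C_1$. The unit $1$ for $\star$ is the class of the empty curve.

A class of codimension $i$ on a component of $\fP$ is said to have \emph{weight} $i+\chi(L)$. We write $F_{[w]}$ for the part of $F$ of weight $w$, and similarly $F_{[\le0]}$. For example $W$ has weight one.
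\end{construction}

\begin{lemma}\label{star-prop}
Weights add under $\star$. The sum defining $F\star G$ is locally finite in each codimension if the weight of $F$ is bounded above or that of $G$ is bounded below. A product of several factors is defined and independent of the bracketing if it consists, from left to right, of factors bounded above, at most one arbitrary factor, and factors bounded below. The same holds for factors bounded above followed by a class on $\fV$.
\end{lemma}

\begin{proof}
Gluing along $r$ nodes adds $r$ to the codimension and subtracts $r$ from the Euler characteristic. Now fix an open substack of finite type and a codimension. As $\sum m_e\to\infty$, the weight on the left factor tends to $+\infty$ and that on the right factor to $-\infty$. This gives finiteness. Both bracketings of a triple product are the sum over all decompositions into three subcurves, with a multiplicity at each node joining two of them. The same estimate, applied successively from the two ends, shows that this sum is finite.
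\end{proof}

Suppose that $F$ equals $1$ on the empty curve and has only weights $\le0$, or only weights $\ge0$. Then it has an inverse $\sum_i(1-F)^{\star i}$ of the same kind, because the $i$-th term vanishes on curves with fewer than $i$ components.

\begin{definition}\label{def-u}
Let $c=c(-R\pi_*L)\in A(\fP)$ be the total Chern class. Let $c^w$ be the weight $w$ part of $c-1$, that is, $c^w=c_{w-\chi(L)}(-R\pi_*L)$ on non-empty curves. By induction on the number of components, the equation $U=1-(U\star(c-1))_{[\le0]}$ has a unique solution with only weights $\le0$, namely
\[ U=\sum_{k\ge0}(-1)^k\sum_{\substack{w_1,\dots,w_k\in\ZZ\\ w_1+\dots+w_i\le0\ \text{for all }i}}c^{w_1}\star\dots\star c^{w_k}. \]
Put $S=U\star c$ and $V=U^{-1}$. Then $V$ has only weights $\le0$, the class $S-1$ has only positive weights, and
\[ c=V\star S. \]
The class $U_{[0]}$ is the part of the above sum with $w_1+\dots+w_k=0$. It is the inverse of $V_{[0]}$.
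\end{definition}

For $I\subset\{1,\dots,n\}$ and $r\ge0$, let $E_{I,r}$ be the part of
\[ \bar M^\bullet_{|I|+r}(Y)\times_{X^r}\bar M^\bullet_{n-|I|+r}(X) \]
that the gluing map $gl$ sends to $\bar M_{g,n}(X,\beta)$. Its virtual class is the Gysin pull-back of the product of the two absolute virtual classes along the diagonal of $X^r$. We denote the gluing points by $q_e$, and the cotangent line classes at them on the second factor by $\psi_e$.

\begin{theorem}\label{closed-thm}
\begin{enumerate}
\item For every smooth hypersurface $Y\subset X$ and all $g,\alpha,\beta$, the push-forward of $[\bar M_{g,\alpha}(X,\beta)]^\vir$ to $\bar M_{g,n}(X,\beta)$ is the finite sum
\begin{multline*}
\sum_{I,\,r}\ \sum_{m\in\ZZ_{>0}^r}\frac{m_1\cdots m_r}{r!}\;gl_*\Big(U_{[0]}(M)\cdot\prod_{i\notin I}\prod_{j=0}^{\alpha_i-1}(j\psi_i+ev_i^*Y)\\
\cdot\prod_{e=1}^r\prod_{j=1}^{m_e-1}(j\psi_e+ev_e^*Y)\cdot[E_{I,r}]^\vir\Big),
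\end{multline*}
where $M=f^*\OO(Y)(\sum m_eq_e-\sum_{i\in I}\alpha_ix_i)$ on the curve mapping to $Y$.
\item In $A(\fP)$ we have
\[ W=\sum_{k\ge1}(-1)^{k-1}\sum_{\substack{w_1+\dots+w_k=1\\ w_1+\dots+w_i\le0\ \text{for }i<k}}c^{w_1}\star\dots\star c^{w_k}. \]
\end{enumerate}
\end{theorem}

The proofs of both theorems are completed in section \ref{sec-general}.

\section{Proof of the recursion for the universal target}\label{sec-rec}

Let $\fP^{(N)}$ and $\fV^{(N)}$ be the stacks obtained by adding $N$ smooth points of the curve, not necessarily distinct. For $N=1$ call the point $x$, and put $\xi=c_1(L|_x)$. Let $\partial$ be the pull-back that forgets $x$. Let $\partial'$ be the pull-back that replaces $L$ by $L(-x)$ and then forgets $x$. For a class on $\fV$, the latter is a class on the substack $s(x)=0$ of $\fV^{(1)}$.

Construction \ref{star} also applies when one of the two classes lives on pointed curves; the point is then required to lie on the corresponding factor. As $x$ lies on exactly one factor,
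\begin{equation}\label{leibniz}
\partial(F\star G)=\partial F\star G+F\star\partial G,
\end{equation}
and likewise for $\partial'$. Multiplication by $\xi$ commutes with $\star$.

\begin{proposition}\label{univ-rec}
The divisor of $s(x)$ on the cycle $\partial Z$ is the cycle
\[ \partial'Z+\partial W\star Z . \]
\end{proposition}

Since $\fZ$ is locally a product, we may assume that $C$ is connected. Let $d=\deg L$. For $d<0$ all terms are zero. We begin with the case of full contact.

\begin{lemma}\label{deg-zero}
Proposition \ref{univ-rec} holds for $d=0$.
\end{lemma}

\begin{proof}
Here $\partial'Z=0$. An equality of cycles can be checked on smooth charts, so we may forget $B$. Take a small smooth chart $\Delta$ of the stack of one-pointed curves. We assume that it has sections through all components of the fibers, and that each node $e$ of the central fiber has an \'etale neighborhood $zz'=u_e$, with the $u_e$ part of a coordinate system on $\Delta$. Adding a trivialization of $L|_x$ turns $\fV^{(1)}$ into a scheme over $\Delta$, by \cite[8.2, theorem 2]{BLR}, and turns $s(x)$ into a function $\lambda$. The subscheme $\tilde Z$ corresponding to $\fZ$ is integral and birational to $\Delta\times\Aff^1_\lambda$.

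\emph{The components of the divisor.} Let $T$ be a component of $\lambda=0$ in $\tilde Z$, so that $\dim T=\dim\Delta$. We may assume that its generic curve has the same dual graph as the central fiber. Let $R$ be a local ring of the normalization of $\tilde Z$ over the generic point of $T$, with valuation $\nu$ and uniformizer $\varpi$. On the curve over $R$, the section $s$ defines a Cartier divisor supported on the special fiber. Let $h_v\ge0$ be its order along the component $C_v$. At a node $e$ joining $C_v$ and $C_w$ with $h_v\ge h_w$, the divisor has an equation $\varpi^{h_w}z^{m_e}$, where $z$ is the coordinate along $C_w$ and $m_e\geq0$. Thus
\begin{equation}\label{slope}
h_v-h_w=m_e\,\nu(u_e).
\end{equation}
Moreover $h_{v(x)}=\nu(\lambda)>0$ for the component $C_{v(x)}$ that contains $x$.

The rational section $s/\varpi^{h_v}$ identifies $L|_{C_v}$ with $\OO(\sum\pm m_eq_e)$. The gluing of these bundles at $e$, and the trivialization at $x$, are given by the residues of the units
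\[ \varpi^{h_w-h_v}u_e^{m_e}\qquad\text{and}\qquad\varpi^{-h_{v(x)}}\lambda . \]
The first of these is $1$ if $m_e=0$. Let $a$ be the number of nodes, and $a'$ the number of those with $m_e>0$. Then $T$ lies in the closure of the image of $\Delta_0\times\Gm^{a'}\times\Gm$, where $\Delta_0=\{u_e=0\text{ for all }e\}$ has codimension $a$.

The image point does not change if we rescale the rational sections by constants that are $1$ where $h_v=0$ and agree across the nodes with $m_e=0$. These rescalings form a torus of some dimension $t\ge1$. It acts freely, since $C$ is connected. Therefore
\[ \dim\Delta=\dim T\le\dim\Delta-a+a'+1-t . \]
This forces $a=a'$ and $t=1$. So $C_1:=C_{v(x)}$ is the only component on which $s$ vanishes, and by (\ref{slope}) every node joins it to another component. Let $C_2$ be the union of the other components. Then $C_1$ and $C_2$ are smooth, the bundles $L|_{C_1}(\sum m_eq_e)$ and $L|_{C_2}(-\sum m_eq_e)$ are trivial, and $s$ trivializes the second. These conditions describe the generic point of a component of $\partial W\star Z$.

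\emph{The multiplicities.} Conversely, take any component $T$ of $\partial W\star Z$, with $r\ge0$ nodes, and a chart around a general point of it. The map $\gamma$ is birational onto $T$, because $s$ determines the decomposition and the $m_e$. So we must show that $T\subset\tilde Z$ and that $\lambda$ has order $\prod m_e$ along $T$. Consider
\[ \hat Z=\{\lambda=t_eu_e^{m_e}\text{ for all }e\}\subset\Delta\times\Aff^1_\lambda\times\Gm^r . \]
This is an integral complete intersection, birational to $\Delta\times\Aff^1_\lambda$. The divisor of $\lambda$ on it is $\prod m_e$ times $\hat T=\Delta_0\times\Gm^r$.

On the curve over $\hat Z$, take the equations $z^{m_e}$ near the node $e$, the equation $\lambda$ along the rest of $C_1$, and $1$ elsewhere. They define a Cartier divisor, because $z^{m_e}=\lambda/(t_ez'^{m_e})$. This divisor gives a birational morphism $\hat Z\to\tilde Z$. It maps $\hat T$ birationally onto $T$, the $t_e$ being the inverse gluing constants. In particular $T\subset\tilde Z$.

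Let $R$ be any valuation ring as above, over the generic point of $T$. By (\ref{slope}) the elements $\lambda/u_e^{m_e}$ are units in $R$, so $\operatorname{Spec}R$ maps to $\hat Z$. This map lifts the given map to $\tilde Z$, since both come from the same Cartier divisor. Hence the local rings of $\tilde Z$ along $T$ and of $\hat Z$ along $\hat T$ have the same normalization. They also have the same residue field. By \cite[example 1.2.3]{F}, the function $\lambda$ has the same order $\prod m_e$ in both.
\end{proof}

\begin{proof}[Proof of proposition \ref{univ-rec}]
Let $d>0$ and argue by induction on $d$. Following Knudsen \cite{Kn}, view a point $y$ of the universal curve over $\fV^{(1)}$ as a curve $C'$ with a second smooth point $y\ne x$. Here $C'$ is obtained from $C$ by inserting a rational bubble if $y$ is $x$ or a node. We pull back $L$ and $s$ to $C'$, and polarize it by $B(y)$. The substack $s(y)=0$ of the universal curve maps smoothly to $\fV^{(1)}$ by $(C',L(-y),s,x)$. We pull back the statement in degree $d-1$ along this map, and push it forward by forgetting $y$.

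On smooth curves, forgetting a zero of a non-zero section of a line bundle of degree $d'$ is a map of degree $d'$. Taking closures, the cycles $Z$ and $W$ for a bundle twisted by $-y$ push forward to $d'Z$ and $d'W$. So the left side gives $d$ times the divisor of $s(x)$, and the first term on the right gives $(d-1)\,\partial'Z$. For the second term there are three cases.
\begin{itemize}
\item No connected component of $C_1$ or $C_2$ is the bubble. Then the decomposition comes from one of $C$, and $y$ moves on the left or on the right factor. The degrees of the two factors add up to $d$, so these terms give $d\cdot\partial W\star Z$.
\item The bubble is a connected component of $C_2$. The twisted bundle has negative degree on it, so the term vanishes.
\item The bubble is a connected component of $C_1$. As $W$ lives on connected curves, the bubble is all of $C_1$. It contains $x$, $y$ and one node, of multiplicity $m$ say. The twisted bundle has degree $m-1$ on it, so only $m=1$ contributes. This gives $\partial'Z$ once.
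\end{itemize}
Dividing by $d$ proves the proposition.
\end{proof}

Let $\tilde S\in A(\fP)$ be the Segre class of the cone $\fZ$. It is the push-forward of $\sum_i\zeta^i\cdot[\PP(\fZ\oplus1)]$, where $\zeta=c_1(\OO(1))$, and the $i$-th term has weight $i$. On non-empty curves the term $i=0$ vanishes, as the fibers have positive dimension. For the same reason the term $i=1$ vanishes on disconnected curves. So $\tilde S-1$ has only positive weights, and $\tilde S_{[1]}=W$.

\begin{corollary}\label{segre-rec}
We have $(1+\xi)\,\partial\tilde S=\partial'\tilde S+\partial W\star\tilde S$.
\end{corollary}

\begin{proof}
On $\PP(\fZ\oplus1)$ the value $s(x)$ is a section of $\OO(1)\otimes L|_x$. It does not vanish on any component of the divisor at infinity. Multiply its divisor by $\sum_i\zeta^i$, push forward, and use proposition \ref{univ-rec}.
\end{proof}

\section{Proof of the closed formula for the universal target}\label{sec-closed}

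The goal of this section is the following statement.

\begin{proposition}\label{univ-closed}
We have $c=V\star\tilde S$ in $A(\fP)$ and $J=V_{[0]}\star Z$ in $A(\fV)$. Equivalently, $\tilde S=S$ and $Z=U_{[0]}\star J$.
\end{proposition}

If there is a marked point on every component of the curve, we can twist $L$ until $H^1$ vanishes, and then come back by the recursion. The general case will be reduced to this one by inserting bubbles.

Call an object of $\fP^{(N)}$ \emph{well-pointed} if every irreducible component contains one of the points $y_1,\dots,y_N$. This is an open condition. We say that an identity holds on well-pointed curves if it holds after pull-back to this open substack, for every $N$. Both factors of a well-pointed curve are well-pointed, so such identities are preserved by $\star$.

\begin{lemma}\label{pointed}
Both identities $c=V\star\tilde S$ and $J=V_{[0]}\star Z$ hold on well-pointed curves.
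\end{lemma}

\begin{proof}
Put $\tilde V=c\star\tilde S^{-1}$, so that $c=\tilde V\star\tilde S$. We have $\partial'c=(1+\xi)\,\partial c$. Expanding both sides by (\ref{leibniz}) and using corollary \ref{segre-rec}, we get
\begin{equation}\label{v-rec}
\partial'\tilde V=(1+\xi)\,\partial\tilde V+\tilde V\star\partial W .
\end{equation}

For $k\in\ZZ_{\ge0}^N$, let $\fO_k\subset\fP^{(N)}$ be the open substack where $L(\sum k_iy_i)$ has $H^1=0$ and has positive Euler characteristic on each connected component. A left factor of an object of $\fO_k$ lies in $\fO_{k'}$, where $k'$ is the part of $k$ belonging to the points on that factor. Indeed, $H^1=0$ is inherited by subcurves, and twisting by the $m_eq_e$ raises the Euler characteristic. We prove by induction on $\sum k$, for all $N$ at once:
\[ (*)\qquad\text{over }\fO_k,\ \tilde V\text{ has only weights}\le0,\text{ and }J=\tilde V_{[0]}\star Z. \]

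Over $\fO_0$ the cone $\fV$ is a vector bundle, of positive rank for each connected component of the curve. So $J=Z$ and $c=\tilde S$ there. As left factors stay in $\fO_0$, the class $\tilde V-1=(c-\tilde S)\star\tilde S^{-1}$ vanishes there, and $(*)$ follows.

For the induction step take $x=y_i$. Replacing $L$ by $L(-x)$ identifies $\fO_k$ with $\fO_{k+e_i}$. By $(*)$, the right side of (\ref{v-rec}) has only codimensions $\le1-\chi(L)=-\chi(L(-x))$ over $\fO_k$. This proves the first half of $(*)$ for $k+e_i$. The part of codimension exactly $1-\chi(L)$ is
\[ \partial'(\tilde V_{[0]})=\xi\,\partial\tilde V_{[0]}+\tilde V_{[0]}\star\partial W, \]
and this also holds on all left factors. Now apply the Gysin map for $s(x)=0$ to $J=\tilde V_{[0]}\star Z$. It takes $\partial J$ to $\partial'J$. It is multiplication by $\xi$ when $x$ is on the left factor, and it is given by proposition \ref{univ-rec} when $x$ is on the right factor. Hence
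\[ \partial'J=\xi\,\partial\tilde V_{[0]}\star Z+\tilde V_{[0]}\star(\partial'Z+\partial W\star Z)=\partial'(\tilde V_{[0]}\star Z). \]
This proves $(*)$.

Every well-pointed open substack of finite type lies in some $\fO_k$, so $(*)$ holds on well-pointed curves. There the class $U\star\tilde V=S\star\tilde S^{-1}$ has only weights $\le0$, and it is $1$ plus terms of positive weight. So it equals $1$, and $\tilde V=V$ on well-pointed curves.
\end{proof}

Next we study the effect of inserting a bubble. Factors of a curve come with twists at their gluing points, so we have to allow such twists.

\begin{construction}
Let $\fQ$ be the stack of curves with line bundles $B$ and $L$, a finite set of distinct smooth points $q$ each labeled by a \emph{twist} $a_q\in\ZZ$, and one further smooth point $y$, subject to the following condition. Either $B$ is ample, or $y$ lies on a \emph{bubble} and $B$ is ample on the other components. A bubble is a smooth rational component with exactly two special points besides $y$, on which $B$ and $L$ have degree zero. We put $M=L(\sum a_qq)$ and measure weights using $\chi(M)$.

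We have $\fQ=\fC\sqcup\fY$, where $\fY$ is the part on which a bubble is a connected component of the curve. By \cite{Kn}, contracting the bubble identifies $\fC$ with the universal curve over the stack of the same data without $y$. There are two maps $j,\kappa:A(\fP)\to A(\fQ)$.
\begin{itemize}
\item The class $jF$ is $F$ evaluated on $(C,B(y),M)$.
\item On $\fC$, the class $\kappa F$ is $F$ evaluated on the contracted curve, with $M$ formed after contracting. On $\fY$ it is zero.
\end{itemize}
The product $\star$ lets $A(\fP)$ act on $A(\fQ)$ from both sides. The factor containing $y$ is regarded as an object of $\fQ$ by adding the points $q_e$ with twists $\pm m_e$. On the other factor we use the twist of $M$.

Both $j$ and $\kappa$ preserve weights and satisfy (\ref{leibniz}). For $j$ this is clear. For $\kappa$ it holds because the universal curve over $\fG$ is the union of the universal curves of the two factors. The remaining decompositions are those in which the factor containing $y$ lies in $\fY$, and they contribute zero.
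\end{construction}

\begin{lemma}\label{bubble}
On the part of $\fQ$ where all twists are non-negative, $jV=\kappa V$.
\end{lemma}

\begin{proof}
On the components of $\fQ$ where the curve consists of a bubble alone, we have $jc=(1+\eta)^{-\chi(M)}$ with $\eta=c_1(L|_y)$. Let $T_\le$ be this class on those components with $\chi(M)\le0$, and let $T_>$ be this class on those with $\chi(M)>0$. Extend both by zero. They have only weights $\le0$ and $>0$, respectively. We claim that, for arbitrary twists,
\begin{equation}\label{telescope}
(j-\kappa)c=T_\le\star c+c\star T_> .
\end{equation}

This is clear on $\fY$, so we work on $\fC$. We may order the points $q$. A bubble at a node does not contribute to the right side: it has $\chi>0$ as a left factor and $\chi<0$ as a right factor. Let $D_q\subset\fC$ be the divisor where the bubble contains $q$. These divisors are disjoint.

Fix $q$, with twist $a$. Let $\psi$ be its cotangent line class on the contracted curve, and put $\theta=1+c_1(L|_q)$. Twisting by $iq$ multiplies $c(-R\pi_*L)$ by $P_i(\psi)$, where
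\[ P_0=1,\qquad P_{i-1}(\psi)=(\theta-i\psi)\,P_i(\psi)\quad\text{for all }i\in\ZZ . \]
Contraction does not change $R\pi_*L$. Before contracting, the cotangent line class is $\psi+D_q$, and $D_q^2=-\psi D_q$. So $q$ contributes to the left side of (\ref{telescope}) the factor
\[ P_a(\psi+D_q)-P_a(\psi)=D_q\cdot\frac{P_a(\psi)-P_a(0)}{\psi}, \]
where the quotient is formed in power series. Put $Q_i=\theta^{i-a}P_i(\psi)$. Then $Q_a=P_a(\psi)$, $Q_0=P_a(0)$, and $Q_i-Q_{i-1}=i\psi\,\theta^{i-a-1}P_i(\psi)$. Hence
\[ \frac{P_a(\psi)-P_a(0)}{\psi}=\sum_{m=1}^{a}m\,\theta^{-(a-m+1)}P_m(\psi)+\sum_{m=1}^{-a-1}m\,\theta^{-(a+m+1)}P_{-m}(\psi). \]
In the first sum, $a-m+1$ runs through the positive values of $\chi$ for the bubble as a right factor. In the second, $a+m+1$ runs through the non-positive values of $\chi$ for the bubble as a left factor. So these are the terms of $c\star T_>$ and $T_\le\star c$ supported on $D_q$. This proves (\ref{telescope}).

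Substitute $c=V\star S$ in (\ref{telescope}), expand by (\ref{leibniz}), and multiply by $U$ on the left and by $S^{-1}$ on the right. We get
\[ U\star\big((j-\kappa)V-T_\le\star V\big)=\big(S\star T_>-(j-\kappa)S\big)\star S^{-1}. \]
The left side has only weights $\le0$ and the right side only weights $>0$. So both vanish, and $(j-\kappa)V=T_\le\star V$. If all twists are non-negative, a bubble has $\chi>0$ as a left factor, and the last product is zero.
\end{proof}

\begin{proof}[Proof of proposition \ref{univ-closed}]
Let $E$ be either $c-V\star\tilde S$ or $J-V_{[0]}\star Z$. From now on $\fC$ denotes the part without points $q$, that is, the universal curve over $\fP$. We write $j,\kappa:\fC\to\fP$ also for the two morphisms. The pull-backs of $R\pi_*L$ and of $\fV$ along them agree, so $jc=\kappa c$ and $jJ=\kappa J$.

We claim that $jE=\kappa E$. Expand the products in $E$ by (\ref{leibniz}). If $y$ is on the left factor, all twists there are positive, and lemma \ref{bubble} applies. If $y$ is on the right factor, all twists there are negative. Then $jZ$ and $\kappa Z$ are cycles in the cone of sections of the untwisted bundle $L$. Closure commutes with flat pull-back, so both are the closure of the same locus over the smooth curves. (Both are empty when the bubble is a connected component.) The two cones therefore coincide, and so do their Segre classes. This proves the claim.

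Now iterate. Let $\fC_1=\fC$, and let $\fC_{i+1}$ be the universal curve of the $i$ times modified family over $\fC_i$. Bubbles are inserted only at nodes, so the earlier points stay smooth, and every bubble carries one of the points. In this way $\fC_N$ is an open substack of $\fP^{(N)}$. It also has a flat projective morphism $\kappa_N$ to $\fP$ that contracts all bubbles. By the claim and induction, $\kappa_N^*E$ is the restriction of the pull-back of $E$ to $\fP^{(N)}$. By lemma \ref{pointed}, $\kappa_N^*E$ thus vanishes over the well-pointed part of $\fC_N$.

It remains to find a complete multisection in that part; the idea is borrowed from de Jong \cite{dJ}. Restrict to a connected open substack of $\fP$ of finite type, and to the part of $E$ of one fixed dimension. For $K\gg0$ let $\fB$ be the following open substack of the vector bundle $\pi_*B^K$. It consists of the sections $b$ that, on each irreducible component, are not identically zero and vanish at some smooth point of $C$.

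On a given component $C_v$, the sections violating this condition form a finite union of lines in $H^0(C_v,B^K)$, together with zero. Restriction to $C_v$ is surjective for large $K$. So the fiberwise codimension of the complement of $\fB$ tends to infinity with $K$. For large $K$ it therefore suffices to show that $E$ vanishes after pull-back to $\fB$.

Put $N=K\deg B$. Let $\fS\subset\fB\times_\fP\fC_N$ be the closure of the locus where $C$ is smooth and $\operatorname{div}b=\sum y_i$. It is projective and generically of degree $N!$ over $\fB$. The zero scheme of $b$ is finite and flat over $\fB$. So at every point of $\fS$, each zero of $b$ is the image of some $y_i$. Hence every component of $C$ carries a point $y_i$, and so does every bubble. That is, $\fS$ lies in the well-pointed part. By the projection formula,
\[ N!\,E=\kappa_{N*}\big([\fS]\cdot\kappa_N^*E\big). \]
The product is the refined one over the smooth stack $\fB\times_\fP\fC_N$. It depends only on the restriction of $\kappa_N^*E$ to a neighborhood of $\fS$, so it is zero. Thus $E=0$. The equivalent form follows by multiplying with $U$ and $U_{[0]}$.
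\end{proof}

\section{Proof of the main theorems for smooth hypersurfaces}\label{sec-general}

It remains to see that the product $\star$ pulls back to the gluing of stable maps. For $I\subset\{1,\dots,n\}$ let $\alpha'$ be the part of $\alpha$ outside $I$, and let $M$ be as in theorem \ref{closed-thm}.

\begin{lemma}\label{split}
Let $F\in A(\fP)$ have weight bounded above, and let $G\in A(\fV)$. Then
\[ (F\star G)_\alpha=\sum_{I,r,m}\frac{m_1\cdots m_r}{r!}\;gl_*\,\Delta_{Y^r}^!\Big(F(M)\cdot[\bar M^\bullet_{|I|+r}(Y)]^\vir\times G_{\alpha'\cup m}\Big). \]
If $F$ and $G$ are cycles, this holds on the preimage of the support of the cycle $F\star G$.
\end{lemma}

\begin{proof}
Under $\tau$ the marked points are distributed over the two factors, which gives the sum over $I$. Ordering the $r$ nodes gives the factor $1/r!$.

Let $\fP'$ be the stack of marked curves $(C_1,B,L)$. Let $\fV'$ be the stack of marked $(C_2,B,L,s)$ with $s(q_e)=0$ for all $e$. Write $\TT_0=B\Gm\times B\Gm\subset\TT$, so that $Y=X\times_\TT\TT_0$. To glue the two curves is to identify the fibers of $L$ and of $B$ at the $q_e$. So the stack of glued objects is $\fP'\times_{\TT_0^r}\fV'$, and it is finite over $\fV(0)$. Its fiber product with the stack of stable maps to $X$ is $\bar M^\bullet_{|I|+r}(Y)\times_{Y^r}\bar M'$, where $\bar M'$ parametrizes the stable maps to $X$ sending the $q_e$ to $Y$. As $\phi^!$ commutes with finite push-forward, we can compute on this space.

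Put $T=T_{X/\TT}$, so that $T|_Y=T_{Y/\TT_0}$. The normalization sequence gives a triangle
\[ R\pi_*f^*T\to R\pi_*f_1^*T\oplus R\pi_*f_2^*T\to\bigoplus_eev_e^*T_{Y/\TT_0}. \]
The middle term consists of the obstruction theories of $\bar M^\bullet(Y)\to\fP'$ and $\bar M'\to\fV'$. The last term is the normal bundle of $Y^r\to(Y\times_{\TT_0}Y)^r$. By the composition rule, $\phi^!$ is the product of the two virtual pull-backs followed by the Gysin map of this morphism. The pull-back $\rho^*$ contributes the smooth pull-back along $(Y\times_{\TT_0}Y)^r\to(Y\times Y)^r$, and the two combine to $\Delta_{Y^r}^!$. Finally, the virtual pull-back of $[\fP']$ is the virtual class of $\bar M^\bullet(Y)$, as in lemma \ref{jets}. So that of $F(M)$ is $F(M)$ times this class. All these operations are refined, which gives the statement about supports.
\end{proof}

\begin{proof}[Proof of theorem \ref{main-thm}]
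Pull back proposition \ref{univ-rec} along the smooth morphism $\fV(\alpha)\to\fV^{(1)}$ given by $\tau$ and $x=x_k$, and apply $\phi^!$. The proposition is an equality of cycles on the preimage of $\fZ$, so the result lies in the Chow group of $\bar M_{g,\alpha}(X,\beta)$. The class $\xi$ becomes $\alpha_k\psi_k+ev_k^*Y$, and $\partial'Z$ becomes $Z_{\alpha+e_k}$.

The last term is computed by lemma \ref{split}, keeping the terms with $k\in I$. The class $W$ vanishes unless the left factor is connected and satisfies (\ref{range}). The class $Z$ of the right factor is the product of the classes of its connected components. Ordering these components, and the nodes on each of them, gives the coefficient of definition \ref{def-d}.
\end{proof}

\begin{proof}[Proof of theorem \ref{closed-thm}]
For (1), apply lemma \ref{split} to $Z=U_{[0]}\star J$ and evaluate $J_{\alpha'\cup m}$ by lemma \ref{jets}. The Gysin maps with $j=0$ at the points $q_e$ combine with the diagonal of $Y^r$ to give the diagonal of $X^r$. The sum is finite because $U_{[0]}(M)=0$ for $\chi(M)>0$. For (2), we have $W=\tilde S_{[1]}=S_{[1]}=(U\star(c-1))_{[1]}$, and we insert the formula for $U$.
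\end{proof}

\section{Enumerative applications}\label{sec-enum}

Applying lemma \ref{split} to $J=V_{[0]}\star Z$ with $\alpha=0$ compares the absolute class with the start of the recursion. Only left factors with $\chi(M)\le0$ contribute. In low genus this leaves very few terms.

\begin{corollary}
Assume that $Y$ has non-negative degree on every curve contained in $Y$. Let $\alpha=(0,\dots,0)$.
\begin{enumerate}
\item If $g=0$, or if $g=1$ and $Y\cdot\beta>0$, then $[\bar M_{g,\alpha}(X,\beta)]^\vir=[\bar M_{g,n}(X,\beta)]^\vir$.
\item If $g=1$ and $Y\cdot\beta=0$, then $[\bar M_{1,\alpha}(X,\beta)]^\vir=[\bar M_{1,n}(X,\beta)]^\vir-[\bar M_{1,n}(Y,\beta)]^\vir$, where the last term is summed over the classes on $Y$ that map to $\beta$.
\end{enumerate}
\end{corollary}

\begin{proof}
A connected component of a left factor, of genus $g'$ and class $\beta'$, has $\chi(M)=Y\cdot\beta'+\sum m_e+1-g'$. This is positive unless the component is the whole curve, $g=1$ and $Y\cdot\beta=0$. In that case $V_{[0]}$ is the fundamental class.
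\end{proof}

In particular, equation (\ref{gathmann}) holds unchanged for every nef $Y$, and starts from the absolute class. This includes the base-point free case anticipated in \cite[remark 4.5]{G1}.

\begin{corollary}
Every descendant relative invariant of $(X,Y)$, in any genus, is given by a finite closed expression in the descendant invariants of $X$ and $Y$. Cohomology classes on $Y$ are allowed at the points with $\alpha_i>0$.
\end{corollary}

\begin{proof}
Use proposition \ref{compare} (2). The equation $Z_\alpha=(U_{[0]}\star J)_\alpha$ holds on $\phi^{-1}\fV(\alpha)$, where the points with $\alpha_i>0$ map to $Y$. The class $U_{[0]}(M)$ is a sum of Chern classes of derived push-forwards on boundary strata. The splitting axiom and Grothendieck-Riemann-Roch, as in \cite{CG}, convert these into descendants.
\end{proof}

\begin{example}
Let $C$ be connected and $\chi(L)=0$, so that $W$ is the closure of the theta divisor. Only $k\le2$ contributes to theorem \ref{closed-thm} (2), and we get
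\[ W=c_1(-R\pi_*L)-\sum\binom{1-\chi(L|_{C_1})}{2}\,[C_1\cup C_2]. \]
The sum is over the boundary divisors with one separating node and $\chi(L|_{C_1})<0$. In genus zero $W=0$. This agrees with the formula: if $L$ has degree $-a$ on $C_1$, the determinant of cohomology vanishes to order $1+2+\dots+(a-1)$ along the divisor.
\end{example}

\begin{example}
Let $\beta=0$, $\alpha=0$ and $g\ge1$, and let $\mathbb E$ be the Hodge bundle. Since $Z$ and $S$ vanish in negative degree, no decomposition with a node contributes. So on constant maps to $Y$,
\[ V_{[0]}=c_{g-1}(\mathbb E^\vee\otimes N_{Y/X}-N_{Y/X})=\sum_{i<g}c_i(\mathbb E^\vee)\,Y^{g-1-i}. \]
The absolute and relative classes differ by this class times $[\bar M_{g,n}(Y,0)]^\vir$. This agrees with the difference of the Euler classes of the two obstruction bundles $\mathbb E^\vee\otimes T_X$ and $\mathbb E^\vee\otimes T_X(-\log Y)$.
\end{example}

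\begin{remark}
For $\sum\alpha>Y\cdot\beta$ the sum in theorem \ref{closed-thm} (1) is zero. This gives relations between the absolute classes of $X$ and $Y$ in every genus. We do not claim that they determine the invariants of $Y$ in higher genus; see \cite{FL} for results under a bound on the degree. We also do not treat divisors with normal crossings, for which the boundary terms need not be combs.
\end{remark}

\end{document}
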